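\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ga}{\Gamma}

\begin{document}
\title{Zariski dense dynamics on rank one loci of translation surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

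\begin{abstract}
We study the action of an arbitrary Zariski dense subgroup of $\SL_2(\R)$ on an affine invariant submanifold of rank one, such as an eigenform locus in genus two. We show that every closed invariant set is a finite union of finite volume manifolds which are linear in period coordinates. For a compactly supported random walk on such a subgroup, we show that every stationary measure is invariant, we list the ergodic ones, and we prove that the walk equidistributes from every starting point. This is the analogue of the theorems of Benoist and Quint for these spaces, which in general are neither homogeneous nor compact.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{A motivating problem}
Let $G=\SL_2(\R)$. Eskin, Mirzakhani and Mohammadi \cite{EM,EMM} proved that $G$-orbit closures in strata of translation surfaces are linear in period coordinates. Benoist and Quint \cite{BQ1,BQ3} proved that on homogeneous spaces rigidity of this kind holds for every Zariski dense subgroup of $G$, however thin. One would like to have both statements at once.

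\begin{problem}\label{prob}
Let $\Ga<G$ be Zariski dense. Describe the closures of the $\Ga$-orbits in a stratum of translation surfaces, and the stationary measures of random walks on $\Ga$.
\end{problem}

We solve this problem, for all $\Ga$, on every affine invariant submanifold of rank one. We do not solve it in higher rank. Here is a special case of the result. Let $\mathcal E_D\subset\mathcal H(1,1)$ be McMullen's locus of unit area eigenforms of discriminant $D$ in genus two \cite{McM2}.

\begin{theorem}\label{thm:example}
Suppose that $D$ is not a square. Let $\Ga<G$ be Zariski dense and let $x\in\mathcal E_D$. Then either $\Ga x$ is finite, or $\overline{\Ga x}=\overline{Gx}$.
\end{theorem}

The first alternative means that a finite index subgroup of $\Ga$ lies in the Veech group of $x$. It can occur when $Gx$ is not closed, because $\mathcal E_D$ contains surfaces with infinitely generated Veech groups \cite{McM1}.

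\subsection{Statements of results}
Consider a stratum of unit area translation surfaces modelled on $(S,\Sigma)$, where $\Sigma$ is the set of zeros and marked points. An affine invariant submanifold is a connected, properly immersed, $G$-invariant suborbifold of finite affine volume. In period coordinates it is the unit area part of $\R^2\otimes H$, for a subspace $H\subset H^1(S,\Sigma;\R)$. Let $Z$ be the kernel of $H\to H^1(S;\R)$. The submanifold has \emph{rank one} if $\dim H/Z=2$; see \cite{Wr2}. Examples are the eigenform and Prym eigenform loci, and the loci of branched covers of lattice surfaces.

Throughout, $X$ is the domain of such an immersion of rank one. We pass to a connected finite cover on which $\Sigma$ is labelled and a level three structure is chosen, so that $X$ is a manifold. Orbits and stationary measures lift to this cover, so the results below descend to the stratum.

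Since $\Sigma$ is labelled, monodromy acts trivially on $Z$. Each subspace $W\subset Z$ therefore defines two foliations of $X$. The leaves of the first are obtained by varying the periods in the directions $\R^2\otimes W$, which leaves the absolute periods fixed. The leaves of the second are obtained by also applying $G$. All these leaves carry a natural volume, which $G$ preserves.

\begin{definition}
A \emph{$\Ga$-cycle} is the union $N$ of a finite $\Ga$-orbit of leaves of finite volume of one of these foliations. We write $\nu_N$ for the volume on $N$, normalised to have mass one.
\end{definition}

Thus a cycle is a finite orbit, a finite union of isoperiodic manifolds of finite volume, or an affine invariant submanifold of $X$.

\begin{theorem}\label{thm:walk}
Let $\mu$ be a compactly supported probability measure on $G$ whose support generates a Zariski dense subgroup $\Ga$. Then every $\mu$-ergodic $\mu$-stationary probability measure on $X$ equals $\nu_N$ for some $\Ga$-cycle $N$. Furthermore, for every $x\in X$ the set $N_x=\overline{\Ga x}$ is a $\Ga$-cycle, and:
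\begin{enumerate}[(1)]
\item The averages $\frac1n\sum_{j=1}^n\mu^{*j}*\delta_x$ converge to $\nu_{N_x}$.
\item For $\mu^{\otimes\mathbb N}$-almost every $(g_1,g_2,\dots)$, the averages $\frac1n\sum_{j=1}^n\delta_{g_j\cdots g_1x}$ converge to $\nu_{N_x}$.
\end{enumerate}
\end{theorem}

In the next two statements $\Ga$ need not be discrete or finitely generated.

\begin{theorem}\label{thm:closed}
Let $\Ga<G$ be Zariski dense. Every closed $\Ga$-invariant subset of $X$ is a finite union of $\Ga$-cycles.
\end{theorem}

\begin{corollary}\label{cor:bounded}
Every bounded orbit in $X$ of a Zariski dense subgroup of $G$ is finite.
\end{corollary}

\subsection{Earlier work and methods}
Eskin and Mirzakhani \cite{EM} classify $\mu$-stationary measures in all ranks when $\mu$ is absolutely continuous. This uses Furstenberg's correspondence with measures invariant under the upper triangular group, and says nothing about a finitely supported $\mu$. In rank one, horocycle invariant measures were classified by Eskin, Marklof and Morris \cite{EMWM} for branched covers of lattice surfaces, and by Bainbridge, Smillie and Weiss \cite{BSW} for the loci $\mathcal E_D$.

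When $X$ is a closed $G$-orbit, Theorem~\ref{thm:walk} is due to Benoist and Quint \cite{BQ1,BQ3}, whose results also apply to spaces of marked tori. See Eskin and Lindenstrauss \cite{EL} for another approach. In general $X$ is only locally modelled on a Lie group: the isoperiodic flows are incomplete, and the holonomy group need not be discrete. For random walks by general diffeomorphisms there are rigidity theorems of Brown and Rodriguez Hertz \cite{BRH}, of Brown, Eskin, Filip and Rodriguez Hertz \cite{BEFR}, and of B\'enard and Zhang \cite{BZ}; see the survey \cite{Fil}. Our setting combines a non-compact space, a zero Lyapunov exponent and many invariant subbundles, and we know of no earlier classification which covers it.

The proof first shows that stationary measures are invariant. That this should follow from the vanishing of an entropy is the invariance principle of \cite{Led,AV}, used in \cite{EM,BRH,EL}. We obtain the vanishing from a convexity property of the masses of small boxes, averaged over scales. This is related to the local entropy averages of Hochman and Shmerkin \cite{HS} and to the submodularity and multislicing estimates of B\'enard and He \cite{BH}.

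Invariant measures are then classified by the exponential drift of \cite{BQ1}. Instead of leafwise measures we compare averages along nearby orbits, as Ratner does in \cite{Rat}, so that no complete flow is needed. For recurrence we use the functions of Eskin and Masur \cite{EMa} (see also \cite{Ath}), in an additive form like that of B\'enard and de Saxc\'e \cite{BdS}. The passage from measures to orbits follows the scheme of \cite{BQ3,EMM}.

Rank one is used to ensure that the derivative of the action does not depend on the base point. In higher rank the derivative involves the Kontsevich--Zorich cocycle, and the arguments below do not apply.

\section{Generalities}\label{sec:gen}

\subsection{A restatement and the structure of the paper}
Unless stated otherwise, $\mu$ and $\Ga$ are as in Theorem~\ref{thm:walk}. We will prove the following.

\begin{theorem}\label{thm:full}\leavevmode
\begin{enumerate}[(a)]
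\item Every $\mu$-stationary probability measure on $X$ is $\Ga$-invariant.
\item There are countably many $\Ga$-cycles, and every ergodic $\Ga$-invariant probability measure is of the form $\nu_N$.
\item Every $x\in X$ lies in a $\Ga$-cycle $N_x$ such that almost every trajectory of the walk starting at $x$ equidistributes with respect to $\nu_{N_x}$.
\item Every sequence of $\Ga$-cycles has a subsequence $(N_i)$ for which there is a $\Ga$-cycle $N$ with $N_i\subset N$ and $\nu_{N_i}\to\nu_N$.
\end{enumerate}
\end{theorem}

Part (a) is proved in \S\ref{sec:stiff}, and part (b) in \S\ref{sec:drift} and \S\ref{sec:count}. In \S\ref{sec:escape} we show that mass neither escapes to infinity nor accumulates on a cycle. In \S\ref{sec:end} we deduce parts (c) and (d) and the statements of the introduction.

\subsection{The local structure of $X$}
The group $L=G\ltimes(\R^2\otimes Z)$ acts simply transitively on the unit area part of $\R^2\otimes H$, and this action commutes with changes of period coordinates. Hence every $v$ in its Lie algebra
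\[
\fl=\fg\oplus(\R^2\otimes Z)
\]
defines a vector field $D_v$ on $X$. These fields trivialise the tangent bundle. We write $e^vx$ for the time one flow of $D_v$ from $x$, when it exists, and $gv$ for $\operatorname{Ad}_gv$. If $e^vx$ is defined and $g\in G$, then so is $e^{gv}gx$, and
\begin{equation}\label{eq:equiv}
g\,e^vx=e^{gv}gx.
\end{equation}

Fix an inner product on $Z$, and give $\fl$ the resulting product Euclidean norm. Let $B$ be its unit ball and let $d=\dim\fl$. Fix a small $r_0\le1$ depending only on $L$. Let $\iota(x)$ be the supremum of those $r\le r_0$ for which $v\mapsto e^vx$ is defined and injective on $rB$. The function $\iota$ is positive and lower semicontinuous. By \eqref{eq:equiv},
\begin{equation}\label{eq:iota}
|\log\iota(gx)-\log\iota(x)|\le2\log\|g\|.
\end{equation}
The chart $v\mapsto e^vx$ identifies the fields $D_v$ with the right invariant fields near the identity of $L$. So for $|v|,|w|\le\iota(x)/20$ we have
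\begin{equation}\label{eq:bch}
\tfrac12\iota(x)\le\iota(e^vx)\le2\iota(x),\qquad e^we^vx=e^{w*v}x,
\end{equation}
where $w*v=w+v+O(|v||w|)$ and $|w*v|\le2|w+v|$.

\subsection{Measures invariant along a foliation}
The $G$-submodules of $\fl$ are the spaces $\R^2\otimes W$ and $\fg\oplus(\R^2\otimes W)$ with $W\subset Z$. They are unimodular subalgebras, and they give the foliations of the introduction. If $\fs$ is a submodule, so is its orthogonal complement $\fs^\perp$.

For a probability measure $\nu$ on $X$ put
\[
\fs(\nu)=\Big\{v\in\fl:\int D_v\varphi\,d\nu=0\text{ for all }\varphi\in C_c^\infty(X)\Big\}.
\]
If $\nu$ is invariant under a Zariski dense subgroup, then $\fs(\nu)$ is a submodule.

\begin{lemma}\label{lem:leaves}\leavevmode
\begin{enumerate}[(1)]
\item A leaf of finite volume is a closed embedded submanifold.
\item If a set of positive volume in a leaf $N$ lies in a leaf $N'$, possibly of another foliation, then $N\subset N'$.
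\item Let $\nu$ be invariant and ergodic under a Zariski dense subgroup, and suppose that it is not the volume on a cycle. Then for every Borel set $A$ with $\nu(A)>0$ there are $x\in A$ and non-zero $v_i\in\fs(\nu)^\perp$ with $v_i\to0$ and $e^{v_i}x\in A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given a submodule $\fs$, cover $X$ by countably many small boxes $U_1\times U_2$ in which $\fs$ and $\fs^\perp$ give the two coordinate foliations. The $\fs$-plaques of a box have volume bounded below. A leaf of finite volume therefore contains only finitely many of them, which gives (1).

The intersection of an $\fs$-leaf with an $\fs'$-leaf is a countable union of $(\fs\cap\fs')$-leaves. In the situation of (2) this forces $\fs\subset\fs'$, and so $N\subset N'$.

For (3) take $\fs=\fs(\nu)$. In each box the conditional measures of $\nu$ on the $\fs$-plaques are invariant under the fields $D_v$, $v\in\fs$. So they are multiples of volume, and $\nu$ is equivalent there to $\mathrm{Leb}\otimes m$ for a measure $m$ on $U_2$. Suppose some $m$ has an atom. Then some leaf has positive mass. On this leaf $\nu$ is locally, and hence globally, a constant multiple of volume. The leaf has finite volume and finitely many translates, so by ergodicity $\nu$ is the volume on a cycle, contrary to assumption. Thus no $m$ has an atom. By Fubini's theorem $A$ meets some $\fs^\perp$-plaque in an uncountable set, and such a set contains a non-isolated point.
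\end{proof}

\subsection{Random matrix products}
We use the following classical facts; see \cite{BL} or \cite[Chapters 4 and 10]{BQbook}. There is $\lambda>0$ such that, when $g$ has law $\mu^{*n}$ and $n\to\infty$:
\begin{itemize}
\item $\frac1n\log\|g\|$ converges to $\lambda$ in probability;
\item the most contracted direction of $g$ converges in law to a non-atomic measure on $\mathbb P^1(\R)$;
\item the mean of $\frac1n\log(|gv|/|v|)$ converges, uniformly in $v\neq0$, to $\lambda$ on $\R^2$ and to $2\lambda$ on $\fg$.
\end{itemize}
In particular, for all large $n$ and all non-zero $v$ in $\R^2$ or in $\fl$,
\begin{equation}\label{eq:expand}
\int\log\frac{|gv|}{|v|}\,d\mu^{*n}(g)\ge\frac{\lambda n}2.
\end{equation}

We will also use the following remark. If $x,y$ are identically distributed random variables and $f\ge0$ is finite, then
\begin{equation}\label{eq:cob}
\mathbb E\,(f(y)-f(x))^+=\mathbb E\,(f(y)-f(x))^-.
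\end{equation}
This is clear for $\min(f,R)$, and follows for $f$ by monotone convergence.

\section{Stiffness -- Proof of Theorem~\ref{thm:full}(a)}\label{sec:stiff}

Let $\nu$ be $\mu$-stationary. Its Furstenberg entropy is
\[
\mathsf h=\int \mathrm{KL}(g\nu\,\|\,\nu)\,d\mu(g)\in[0,\infty],
\]
where $\mathrm{KL}$ denotes relative entropy. By stationarity and the chain rule,
\[
\int\mathrm{KL}(gg'\nu\|\nu)\,d\mu(g')=\mathsf h+\mathrm{KL}(g\nu\|\nu).
\]
So replacing $\mu$ by $\mu^{*n}$ replaces $\mathsf h$ by $n\mathsf h$. We must show that $\mathsf h=0$. In this section $C$ denotes constants depending only on $L$ and $\mu$.

\subsection{Masses of small boxes}
For a symmetric convex body $E\subset\fl$ and a large real number $k$, put
\[
E_k(x)=\{e^vx:v\in e^{-k}\iota(x)E\}.
\]
Suppose that $E$ and $E'$ lie between $R^{-1}B$ and $RB$, and that $k$ is large in terms of $R$. By \eqref{eq:bch} and the injectivity of the charts,
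\begin{gather}
y\in E_k(x)\ \Longrightarrow\ x\in(2E)_k(y),\qquad E_k(x)\cap E'_k(x)=(E\cap E')_k(x),\label{eq:box1}\\
y\in E_k(x),\ z\in E'_k(x)\ \Longrightarrow\ z\in\big(4(E+E')\big)_k(y).\label{eq:box2}
\end{gather}
In particular, if $E_k(x)$ meets $E_k(x')$, then $x'\in(16E)_k(x)$.

\begin{lemma}\label{lem:mass}
Let $m,m'$ be probability measures on $X$ and let $k$ be large as above.
\begin{enumerate}[(1)]
\item Let $\varphi\ge0$ be continuous and put $\varphi_k(y)=\sup\{\varphi(x):x\in(2B)_k(y)\}$. Then
\[
\int\varphi(x)\,\frac{m'(B_k(x))}{m(B_{k-3}(x))}\,dm(x)\le\int\varphi_k\,dm'.
\]
\item For every $t\geq0$, the function $\log\big(m(B_k(x))/m(B_{k+t}(x))\big)$ has norm at most $dt+C$ in $L^2(m)$.
\item With $F=E+E'$,
\[
\int\frac{m(E_k(x))\,m(E'_k(x))}{m\big((16(E\cap E'))_k(x)\big)\,m\big((24F)_k(x)\big)}\,dm(x)\le1.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
All three parts use Fubini's theorem and the following observation: if $A\subset E_k(x)$ for every $x\in A$, then $\int_Adm(x)/m(E_k(x))\le1$.

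For (1), fix $y$ and apply the observation to $A=\{x:y\in B_k(x)\}$, using $16<e^3$.

For (2), the same set $A$ lies in $(2B)_k(y)$. By \eqref{eq:bch} it can be cut into at most $Ce^{dt}$ pieces, each of which lies in $B_{k+t}(x)$ for each of its points $x$. So the ratio $m(B_k(x))/m(B_{k+t}(x))$, which is at least $1$, has mean at most $Ce^{dt}$. Markov's inequality gives the bound on its logarithm.

For (3), fix $y,z$ and let $A$ be the set of $x$ with $y\in E_k(x)$ and $z\in E_k'(x)$. For $x\in A$, \eqref{eq:box1} and \eqref{eq:box2} give
\[
A\subset(16(E\cap E'))_k(x),\qquad z\in(4F)_k(y)\subset(24F)_k(x).
\]
So the integral is at most
\[
\iint\frac{\mathbf 1[z\in(4F)_k(y)]}{m((4F)_k(y))}\,dm(z)\,dm(y)\le1.\qedhere
\]
\end{proof}

Put $I_k(E,x)=-\log\nu(E_k(x))$. For large $J$ define
\[
\Phi_J(E)=\frac1J\int_J^{2J}\!\!\int_X\big(I_k(E,x)-I_k(B,x)\big)\,d\nu(x)\,dk.
\]
By Lemma~\ref{lem:mass}(2), the inner integrand is bounded in $L^1(\nu)$ in terms of $R$. The function $\Phi_J$ decreases when $E$ grows, and $\Phi_J(B)=0$.

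Let $\alpha_J=\frac1J\int(I_{2J}(B,x)-I_J(B,x))\,d\nu(x)$. This lies in $[0,d+1]$ for large $J$. Since $(e^{-t}E)_k=E_{k+t}$, shifting the variable $k$ gives
\begin{equation}\label{eq:scale}
\Phi_J(e^{-t}E)=\Phi_J(E)+t\alpha_J+o(1).
\end{equation}
Here and below $o(1)$ refers to $J\to\infty$, uniformly for bounded $R$ and $t$. Lemma~\ref{lem:mass}(3), Jensen's inequality and \eqref{eq:scale} give
\begin{equation}\label{eq:submod}
\Phi_J(E)+\Phi_J(E')\ge\Phi_J(E\cap E')+\Phi_J(E+E')-C-o(1).
\end{equation}

\subsection{A lower bound from convexity}

\begin{proposition}\label{prop:lower}
As $n\to\infty$,
\[
\liminf_{J\to\infty}\int\Phi_J(g^{-1}B)\,d\mu^{*n}(g)\ge-o(n).
\]
\end{proposition}

\begin{proof}
Let $a_t=\operatorname{diag}(e^t,e^{-t})$ and choose an orthonormal basis of $\fl$ which diagonalises it. For $w\in\R^d$ let $Q_w$ be the box $\{|v_j|\le e^{-w_j}\}$. Fix $q\in G$ and put
\[
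\sigma(w)=\Phi_J(qQ_w)+\Phi_J(qQ_{-w}).
\]
Write $|w|$ for the vector of absolute values. We have $Q_w\cap Q_{-w}=Q_{|w|}$ and $Q_w+Q_{-w}\subset2Q_{-|w|}$. So \eqref{eq:submod} gives $\sigma(w)\ge\sigma(|w|)-C-o(1)$. By \eqref{eq:scale}, adding the same constant to all entries of $w$ changes $\sigma(w)$ by $o(1)$.

Now $a_tQ_0=Q_w$ for a vector $w$ with entries in $\{0,\pm t,\pm2t\}$. For $t\ge0$ the vector $w'=|w|-t$ has entries in $\{0,\pm t\}$. The vector $w''=|w'|-t/2$ has entries $\pm t/2$, so $|w''|$ is constant. Three applications of the previous paragraph give
\begin{equation}\label{eq:convex}
\Phi_J(qa_tQ_0)+\Phi_J(qa_{-t}Q_0)\ge2\Phi_J(qQ_0)-C-o(1).
\end{equation}

Let $\eps>0$, let $n$ be large, and let $g,g'$ be independent with law $\mu^{*n}$. With probability at least $1-\eps$, both norms lie between $e^{(\lambda-\eps)n}$ and $e^{(\lambda+\eps)n}$, and the two most contracted directions make an angle at least $e^{-\eps n}$. In that case choose $q\in G$ with columns in these two directions and with $\|q\|\le e^{\eps n}$. Looking at columns, we see that $gqa_{\lambda n}$ and $g'qa_{-\lambda n}$ have norm at most $2e^{2\eps n}$. Therefore
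\[
g^{-1}B\subset e^{C\eps n}qa_{\lambda n}Q_0,\qquad g'^{-1}B\subset e^{C\eps n}qa_{-\lambda n}Q_0,\qquad qQ_0\subset e^{C\eps n}B.
\]
By \eqref{eq:scale} and \eqref{eq:convex}, we get $\Phi_J(g^{-1}B)+\Phi_J(g'^{-1}B)\ge-C\eps n-o(1)$. On the remaining event the sum is at least $-Cn-o(1)$, since $\mu$ has compact support. Taking expectations finishes the proof.
\end{proof}

\subsection{An upper bound from entropy}

\begin{proposition}\label{prop:upper}
As $n\to\infty$,
\[
\limsup_{J\to\infty}\int\Phi_J(g^{-1}B)\,d\mu^{*n}(g)\le-n\mathsf h+o(n).
\]
\end{proposition}

\begin{proof}
Let $(g,x)$ have law $\mu^{*n}\otimes\nu$ and put $y=gx$. Then $y$ has law $\nu$, and given $g$ it has law $g\nu$. Let $\tau=\log\iota(y)-\log\iota(x)$. By \eqref{eq:iota}, $\tau/n$ is bounded. It tends to $0$ in probability because $x$ and $y$ both have law $\nu$. Thus $\|\tau\|_2=o(n)$.

Put $I'_k=-\log g\nu(B_k(y))$. By \eqref{eq:equiv} we have $I_k(g^{-1}B,x)=I'_{k+\tau}$. Hence
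\[
I_k(g^{-1}B,x)-I_k(B,x)=\big[I'_{k+\tau}-I'_{k-3}\big]+\big[I'_{k-3}-I_k(B,y)\big]+\big[I_k(B,y)-I_k(B,x)\big].
\]
We average over $k\in[J,2J]$ and estimate the mean of each bracket.

Since $I'_k$ is monotone in $k$, for large $J$ the first averaged bracket has absolute value at most $(|\tau|+3)(I'_{3J}-I'_{J/2})/J$. By Cauchy--Schwarz and Lemma~\ref{lem:mass}(2) for $m=g\nu$, the mean of this is $o(n)$.

The second bracket is $\log R_k$, where $R_k=\nu(B_k(y))/g\nu(B_{k-3}(y))$. Lemma~\ref{lem:mass}(1) gives $\int R_k\,dg\nu\le1$, so the positive part of this bracket is integrable. For $\varphi\in C_c(X)$, the same lemma and Jensen's inequality give
\[
\int\log R_k\,dg\nu\le\log\int(e^\varphi)_k\,d\nu-\int\varphi\,dg\nu.
\]
Let $k\to\infty$ and take the infimum over $\varphi$. By the Donsker--Varadhan formula,
\[
\limsup_{k\to\infty}\int\log R_k\,dg\nu\le-\mathrm{KL}(g\nu\|\nu).
\]
The integrals on the left are non-positive. By Fatou's lemma, the mean of the second averaged bracket has upper limit at most $-n\mathsf h$ as $J\to\infty$.

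The sum of the three averaged brackets is integrable. So the negative part of the third is integrable, and its mean is zero by \eqref{eq:cob}.
\end{proof}

The two propositions give $\mathsf h=0$. Hence $g\nu=\nu$ for $\mu$-almost every $g$, and so for every $g\in\supp\mu$. This proves Theorem~\ref{thm:full}(a).

\section{The drift argument}\label{sec:drift}

Let $C^+\subset\R^2$ be the closed first quadrant and let $C^-=\{u:u_1u_2\le0\}$. After a change of basis, $\Ga$ contains matrices $g_1,g_2$ with positive entries which satisfy $|g_iu|\ge e|u|$ on $C^+$ and
\begin{equation}\label{eq:schottky}
g_1C^+\cap g_2C^+=\{0\},\qquad g_1^{-1}C^-\cap g_2^{-1}C^-=\{0\}.
\end{equation}
Indeed, take two hyperbolic elements with four distinct fixed points. After inverting one of them if necessary, there are two lines which separate the attracting directions from the repelling ones. Use these lines as axes and pass to high even powers.

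The group $\Ga_0=\langle g_1,g_2\rangle$ is Zariski dense. This section proves the following.

\begin{proposition}\label{prop:drift}
Every ergodic $\Ga_0$-invariant probability measure $\nu$ on $X$ is the volume on a $\Ga_0$-cycle.
\end{proposition}

\subsection{The suspension and its tail}
Give $\{g_1,g_2\}^{\mathbb N}$ the uniform Bernoulli measure $\beta$ and the shift $\mathsf S$. For a sequence $b$, let $u_b$ be the unit vector in $\bigcap_nb_1\cdots b_nC^+$. The map $b\mapsto u_b$ is continuous, and it is injective by \eqref{eq:schottky}. We have $b_1u_{\mathsf Sb}=e^{\theta(b)}u_b$ for a continuous function $\theta\ge1$. Let
\[
U=\{e^ku_b:0\le k<\theta(b)\}\subset\R^2,
\]
and let $\eta$ be the normalised image of $d\beta\,dk$. It gives zero mass to each line through the origin. Put $\Omega=U\times X\subset\R^2\times X$ and $m=\eta\otimes\nu$.

The map $(b,x)\mapsto(\mathsf Sb,b_1^{-1}x)$ preserves $\beta\otimes\nu$, and it is ergodic by Kakutani's random ergodic theorem. Its suspension under $\theta$ is an ergodic measure preserving semi-flow $T_t$ on $(\Omega,m)$. Explicitly, for $u=e^ku_b$,
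\[
T_t(u,x)=(e^ta^{-1}u,\,a^{-1}x),
\]
where $a=b_1\cdots b_n$ and $n$ is maximal with $\sum_{j<n}\theta(\mathsf S^jb)\le k+t$.

We describe the fibre of $T_t$ through $(u,x)$, for an integer $t>\max\theta$. Put $u_0=e^ta^{-1}u$. Form a random word $a'$ by multiplying on the left by independent uniform letters, stopping as soon as $|a'u_0|\ge e^t$. The fibre consists of the points
\[
(hu,hx),\qquad h=a'a^{-1}.
\]
The inverse branch of $T_t$ associated with $a'$ multiplies $m$ by $2^{-\mathrm{length}(a')}$, which is the probability of $a'$. So the conditional expectation of a function $\varphi$ given $T_t$ is
\begin{equation}\label{eq:Pt}
P_t\varphi(u,x)=\mathbb E\,\varphi(hu,hx).
\end{equation}
The law of $h$ depends on $u$ and $t$, but not on $x$.

\begin{lemma}\label{lem:norm}
With probability at least $1/2$ we have $\|h\|\asymp e^{2t}$, with constants depending only on $g_1,g_2$.
\end{lemma}

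\begin{proof}
A non-negative matrix expands the vectors of any closed cone meeting $C^-$ only at $0$ by a factor comparable to its norm. Applying this to $u_0$ gives $\|a\|\asymp\|a'\|\asymp e^t$, and so $\|h\|\ll e^{2t}$.

With probability $1/2$ the rightmost letters $g$ of $a$ and $g'$ of $a'$ differ. Let $y=(1,-1)$. Then $a^{-1}y\in g^{-1}C^-$ and $|a^{-1}y|\asymp\|a\|$. By \eqref{eq:schottky}, the cone $g'g^{-1}C^-$ meets $C^-$ only at $0$. Hence $|hy|\gg\|a'\|\|a\|$.
\end{proof}

Let $m_\omega$ be the conditional measures of $m$ with respect to the tail $\sigma$-algebra of the semi-flow. By the reverse martingale theorem, for almost every $\omega$,
\begin{equation}\label{eq:generic}
P_t\varphi(\omega)\to m_\omega(\varphi)\quad\text{for all }\varphi\in C_c(\R^2\times X),
\end{equation}
as $t\to\infty$ through the integers. Since $T_s$ preserves $m$ and the tail $\sigma$-algebra, we have $(T_s)_*m_\omega=m_{T_s\omega}$ almost surely for each $s\ge0$.

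\subsection{The unstable directions}
For $u\in\R^2$ let $e_u\in\fg$ be the nilpotent map $y\mapsto\det(u,y)u$. For $p=(r,w)\in\R\oplus Z$ put
\[
p_u=re_u+u\otimes w\in\fl.
\]
Then $gp_u=p_{gu}$ for $g\in G$. In particular, whether $p_u$ lies in a given submodule does not depend on $u\ne0$.

Let $\partial_p$ be the vector field on $\R^2\times X$ which equals $D_{p_u}$ on $\{u\}\times X$. Put
\[
V_\omega=\{p:m_\omega(\partial_p\varphi)=0\text{ for all }\varphi\in C_c^\infty(\R^2\times X)\}.
\]

\begin{lemma}\label{lem:V}
The space $V_\omega$ is almost surely equal to a fixed space $V$. Moreover $p_u\in\fs(\nu)$ for all $p\in V$ and all $u$.
\end{lemma}

\begin{proof}
Since $\partial_p$ does not move $u$, the identity defining $V_\omega$ persists when $m_\omega$ is restricted to a Borel set of the form $A\times X$. We can cut $\Omega$ into finitely many such sets, on each of which $T_s$ is the restriction of a diffeomorphism of $\R^2\times X$. These diffeomorphisms carry $\partial_p$ to $\partial_{\delta_sp}$, where $\delta_s(r,w)=(e^{-2s}r,e^{-s}w)$. Hence $V_{T_s\omega}\supset\delta_sV_\omega$. Equality holds almost surely because $T_s$ preserves $m$.

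The law of $V_\omega$ is therefore a $\delta_s$-invariant measure on the Grassmannian. Every $\delta_s$-orbit there converges to a fixed point. By Poincar\'e recurrence, $V_\omega$ is almost surely fixed. So it is $T_s$-invariant, and hence constant.

Integrating over $\omega$, we get $m(\partial_p\varphi)=0$ for $p\in V$ and all $\varphi$. As $m=\eta\otimes\nu$, this says that $p_u\in\fs(\nu)$ for almost every $u$, and hence for every $u$.
\end{proof}

\subsection{The exponential drift -- Proof of Proposition~\ref{prop:drift}}
Suppose that $\nu$ is not the volume on a cycle, and let $\fh=\fs(\nu)^\perp$. We will find a non-zero $p\in V$ with $p_u\in\fh$, which contradicts Lemma~\ref{lem:V}.

\medskip\noindent\textbf{Step 1: Nearby points.}
By Lusin's theorem there is a compact set $K\subset\Omega$ with $m(K)>0.99$, on which \eqref{eq:generic} holds, $V_\omega=V$, and $\omega\mapsto m_\omega$ is continuous. By \eqref{eq:generic}, two points of $K$ in the same fibre of some $T_t$ have the same $m_\omega$.

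Let $K'$ be the set of $\omega\in K$ with $P_t\mathbf 1_K(\omega)>0.9$ for all integers $t>\max\theta$. Doob's maximal inequality gives $m(K')\ge0.89$. So the set
\[
A=\big\{x:\eta\{u:(u,x)\in K'\}>2/3\big\}
\]
has positive measure. Lemma~\ref{lem:leaves}(3) gives $x\in A$ and $y_i=e^{v_i}x\in A$ with $v_i\in\fh\setminus\{0\}$ and $v_i\to0$.

Write $v_i=\xi_i+z_i$ with $\xi_i\in\fg$ and $z_i\in\R^2\otimes Z$. Define
\[
c_u(\xi)=\det(u,\xi u)\in\R,\qquad c_u(z)=(\det(u,\cdot)\otimes\mathrm{id})z\in Z.
\]
For fixed non-zero $\xi$ and $z$, these vanish for at most two directions $u$ and at most one direction $u$, respectively. Pass to a subsequence along which each of $\xi_i$ and $z_i$ is either always zero or converges in direction. Then for $u$ outside three lines, and for large $i$,
\begin{equation}\label{eq:cu}
|c_u(\xi_i)|\asymp|\xi_i|,\qquad|c_u(z_i)|\asymp|z_i|.
\end{equation}

The set of $u$ such that $(u,x)\in K'$ and $(u,y_i)\in K'$ for infinitely many $i$ has measure at least $1/3$. Fix such a $u$ satisfying \eqref{eq:cu}, pass to the corresponding subsequence, and put $\omega=(u,x)$. From now on implied constants may depend on these choices.

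\medskip\noindent\textbf{Step 2: The drift.}
Let $\eps>0$ be small. Let $t_i$ be the least integer with
\[
e^{4t_i}|\xi_i|+e^{2t_i}|z_i|\ge\eps.
\]
Then $t_i\to\infty$, and the left side is at most $e^4\eps$. By Lemma~\ref{lem:norm} and the definition of $K'$, some value $h_i$ of the random matrix in \eqref{eq:Pt}, at time $t_i$, satisfies
\[
\|h_i\|\asymp e^{2t_i},\qquad(h_iu,h_ix)\in K,\qquad(h_iu,h_iy_i)\in K.
\]
Both $u$ and $h_iu$ lie in $U$. So we can write
\[
h_i=q_i\begin{pmatrix}1&\tau_i\\0&1\end{pmatrix}q^{-1},\qquad|\tau_i|\asymp e^{2t_i},
\]
where $q,q_i\in G$ are bounded and have first columns $u$ and $h_iu$. The lower left entry of $q^{-1}\xi q$ is $c_u(\xi)$, and the second component of $q^{-1}z$ is $c_u(z)$. Multiplying out gives
\[
h_i\xi_i=-\tau_i^2c_u(\xi_i)\,e_{h_iu}+O(|\tau_i||\xi_i|),\qquad h_iz_i=\tau_i\,h_iu\otimes c_u(z_i)+O(|z_i|).
\]
By \eqref{eq:cu}, we obtain $h_iv_i=(p_i)_{h_iu}+o(1)$ for some $p_i\in\R\oplus Z$ with $|p_i|\asymp\eps$.

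By \eqref{eq:equiv} we have $h_iy_i=e^{h_iv_i}h_ix$. The function $\iota$ is bounded below on the projection of $K$. So for small $\eps$ we may pass to a limit along a subsequence. We get $p\in\R\oplus Z$ and two points of $K$,
\[
\omega'=(u',x'),\qquad\omega''=(u',e^{p_{u'}}x'),
\]
with $|p|\asymp\eps$ and $p_{u'}\in\fh$. Continuity on $K$ gives
\[
m_{\omega'}=m_\omega,\qquad m_{\omega''}=\lim_im_{(u,y_i)}=m_\omega.
\]

\medskip\noindent\textbf{Step 3: Invariance.}
Let $\Psi_p$ be the partially defined time one map of $\partial_p$. Fix $\varphi\in C_c^\infty(\R^2\times X)$. If $\eps$ is small in terms of $\varphi$, then the image of $\Psi_p$ contains $\supp\varphi$. So $\varphi\circ\Psi_p$, extended by zero, is smooth and compactly supported.

By \eqref{eq:equiv}, for every $h\in G$ the map $\Psi_p$ is defined at $(hu',hx')$ and sends it to $(hu',he^{p_{u'}}x')$. Thus \eqref{eq:Pt} gives $P_t\varphi(\omega'')=P_t(\varphi\circ\Psi_p)(\omega')$. Letting $t\to\infty$, we get
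\[
m_\omega(\varphi\circ\Psi_p-\varphi)=0.
\]
Now let $\eps\to0$ along a sequence for which $p/|p|$ converges to a unit vector $p^*$. Dividing by $|p|$ gives $m_\omega(\partial_{p^*}\varphi)=0$ for every $\varphi$. So $p^*\in V$, while $p^*_u\in\fh$. This is the required contradiction. \qed

\section{Countability -- Proof of Theorem~\ref{thm:full}(b)}\label{sec:count}

For affine invariant submanifolds the next lemma is known \cite{EMM,Wr1}. As in \cite{Wr1}, we recover a leaf from the monodromy of returning orbits.

\begin{lemma}\label{lem:count}
A Zariski dense subgroup of $G$ has only countably many cycles.
\end{lemma}

\begin{proof}
Fix hyperbolic elements $\gamma_1,\gamma_2$ of the subgroup with no common fixed point. Fix one chart from a countable atlas of period coordinates, with values in $\R^2\otimes H$. Let $P$ be a plaque in this chart of an $\fs$-leaf which belongs to a cycle. It suffices to show that there are countably many possibilities for $P$. Let $H'$ be the smallest subspace with $P\subset\R^2\otimes H'$. Every non-empty open subset of $P$ gives the same $H'$, and $H'+Z=H$.

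Let $\gamma\in\{\gamma_1,\gamma_2\}$. By Poincar\'e recurrence on the cycle, almost every $z\in P$ is a limit of points of $P$ which are its images under powers $\gamma^n$, $n\to\infty$. Near $z$ such a power acts by $\gamma^n\otimes M$, where $M$ is an integral automorphism of $H^1(S,\Sigma;\R)$. This $M$ preserves $H$ and $H'$ and is the identity on $Z$. We have
\begin{equation}\label{eq:return}
(\gamma^n\otimes M)z=gz+\zeta_0,
\end{equation}
where $g\to1$ in $G$ and $\zeta_0\to0$ in $\R^2\otimes Z$ along the sequence of returns.

Put $h=g^{-1}\gamma^n$, so that $|\operatorname{tr}h|\asymp\|h\|\to\infty$. The image $\bar z$ of $z$ in $\R^2\otimes(H/Z)$ has rank two. So \eqref{eq:return} shows that the eigenvalues of $M$ on $H/Z$ are those of $h^{-1}$, and these differ from $1$. Hence $H=H_M\oplus Z$, where
\[
H_M=(M-1)H=(M-1)H'\subset H'.
\]
Let $\zeta$ be the component of $z$ in $\R^2\otimes Z$ for this splitting. By \eqref{eq:return}, $(h-1)\zeta=g^{-1}\zeta_0$. Since $\|(h-1)^{-1}\|=\|h-1\|/|2-\operatorname{tr}h|$ is bounded, we get $\zeta\to0$.

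Thus almost every point of $P$ is a limit of points of spaces $\R^2\otimes H_M$ with $H_M\subset H'$. It follows that $H'$ is a finite sum of spaces $H_M$. There are therefore countably many possibilities for $H'$.

If $\fg\subset\fs$, then $P$ is open in the unit area part of $\R^2\otimes H'$, and we are done. Otherwise $\bar z$ is constant on $P$, and $P$ is open in the set of points of $\R^2\otimes H'$ lying over $\bar z$. In this case $g=1$ in \eqref{eq:return}. So $\bar z$ is fixed by maps $\gamma_1^{n_1}\otimes M_1$ and $\gamma_2^{n_2}\otimes M_2$ from a countable list, with $n_1,n_2\ge1$. Two unit area points fixed by both maps differ by an element of $G$ which commutes with $\gamma_1^{n_1}$ and $\gamma_2^{n_2}$, and hence by $\pm1$. So there are countably many possibilities for $\bar z$ too.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:full}(b)]
Let $\nu$ be $\Ga$-invariant and ergodic. By Proposition~\ref{prop:drift} and Lemma~\ref{lem:count}, it is a countable convex combination of volumes on $\Ga_0$-cycles. Among the leaves of finite volume and positive $\nu$-measure, choose one of least dimension. Its $\Ga$-translates are disjoint or equal, and they have the same mass. So they form a $\Ga$-cycle $N$, and $\nu(N)=1$ by ergodicity.

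Each $\Ga_0$-cycle which occurs in $\nu$ lies in $N$ and has dimension at least $\dim N$. It is therefore a union of leaves of $N$. Hence $\nu$ is a multiple of volume on each leaf of $N$, and invariance gives $\nu=\nu_N$.
\end{proof}

\section{Non-escape of mass}\label{sec:escape}

\subsection{An additive contraction criterion}
Let $f\ge0$ be a finite Borel function on a $\Ga$-invariant Borel set $X_f\subset X$. We call $f$ \emph{tame} if there is $C_f$ with $|f(gx)-f(x)|\le C_f$ for all $g\in\supp\mu$ and $x\in X_f$. Put
\[
\Delta_nf(x)=\int\big(f(gx)-f(x)\big)\,d\mu^{*n}(g).
\]
Fix a smooth convex function $\psi$ with $\psi=0$ on $(-\infty,1]$ and $\psi'=1$ on $[2,\infty)$. Let $\psi_R(s)=R\psi(s/R)$. A sequence of probability measures $\nu_i$ on $X_f$ is \emph{balanced for $f$} if
\[
\liminf_{i\to\infty}\int\Delta_n(\psi_R\circ f)\,d\nu_i\ge0\qquad\text{for all integers }n,R\ge1.
\]

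A sequence of $\Ga$-invariant measures on $X_f$ is balanced, by \eqref{eq:cob}. So is the sequence of empirical measures of almost every trajectory $(x_j)$ starting in $X_f$. To see this, put $F=\psi_R\circ f$. The variables $F(x_{j+n})-F(x_j)-\Delta_nF(x_j)$ are bounded martingale differences along each residue class modulo $n$, so their averages tend to $0$. The sums of $F(x_{j+n})-F(x_j)$ telescope, and they are bounded below because $F\ge0$.

\begin{lemma}\label{lem:criterion}
Let $f$ be tame and let $(\nu_i)$ be balanced for $f$. Suppose that for every $\eps>0$ there are a Borel set $A$ and integers $n,R_0\ge1$ such that
\[
\limsup_i\nu_i(X\setminus A)\le\eps,\qquad\Delta_nf\le-\lambda n/4\ \text{ on }A\cap\{f>R_0\}.
\]
Then $\lim_{R\to\infty}\limsup_i\nu_i\{f>R\}=0$.
\end{lemma}

\begin{proof}
Taylor's formula gives $\Delta_n(\psi_R\circ f)=\psi_R'(f)\Delta_nf+O(n^2/R)$. For $R\ge R_0$ the main term is at most
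\[
-\tfrac{\lambda n}4\,\mathbf 1_{A\cap\{f>2R\}}+C_f\,n\,\mathbf 1_{X\setminus A}.
\]
Integrating, we get $\limsup_i\nu_i\{f>2R\}\le(1+4C_f/\lambda)\eps+O(n/R)$. Let $R\to\infty$ and then $\eps\to0$.
\end{proof}

\subsection{The cusp}
We follow Eskin and Masur \cite{EMa}. A \emph{complex} in a surface $x$ is a subcomplex $\cK$, containing $\Sigma$, of a triangulation by saddle connections. Its \emph{complexity} is its total number of edges and triangles. Let $k^*$ be the complexity of a whole triangulation, and let $|\partial\cK|$ be the length of the longest edge in the topological boundary of $\cK$.

A complex of complexity $k\ge1$ is \emph{admissible} if its area is at most $4^{k-k^*-1}$. Put
\[
\ell_k(x)=\min\big(\{1\}\cup\{|\partial\cK|:\cK\text{ admissible of complexity }k\}\big),\qquad f_k=-\log\ell_k.
\]
The functions $f_k$ are tame, and $f_{k^*}=0$. Since $\ell_1$ is the length of the shortest saddle connection, capped at $1$, the sublevel sets of $f_1$ are compact.

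\begin{lemma}\label{lem:complex}
Let $r\le2^{-k^*}$. Suppose that $x$ has two admissible complexes $\cK_1,\cK_2$ of complexity $k$ which differ as sets, with $|\partial\cK_1|,|\partial\cK_2|\le r$. Then $\ell_j(x)\le3r$ for some $j>k$.
\end{lemma}

\begin{proof}
Suppose first that each complex contains the boundary of the other, and say $\cK_2\not\subset\cK_1$. Then $\cK_1\cup\cK_2$ is obtained from $\cK_1$ by adding components of its complement. It is admissible, it has greater complexity, and its boundary lies in $\partial\cK_1$.

Otherwise we may assume that some saddle connection $\gamma$ of length at most $r$ is not contained in $\cK_1$. If its interior misses $\cK_1$, add it to $\cK_1$. If not, $\gamma$ contains a segment $PQ$ whose interior misses $\cK_1$, where $P$ is interior to a boundary edge $e$, and $Q$ is in $\Sigma$ or is interior to a boundary edge $e'$.

Move a point from $P$ to $Q$. If $Q\notin\Sigma$, continue along $e'$ to an endpoint, in a direction in which the height above $e$ does not decrease. Consider the flat triangle with base $e$ and with the moving point as apex. It is immersed, with interior disjoint from $\cK_1$, up to the first time that it meets $\Sigma$ away from its base. At that time choose such a point of $\Sigma$ of least height. Together with $e$ it spans a triangle which meets $\Sigma$ only at its vertices, and which is therefore embedded away from them. This triangle has sides at most $3r$ and area at most $r^2$. Adding it to $\cK_1$ gives the required complex.
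\end{proof}

\begin{proposition}\label{prop:tight}
A sequence $(\nu_i)$ which is balanced for all the functions $f_k$ is tight.
\end{proposition}

\begin{proof}
We prove the conclusion of Lemma~\ref{lem:criterion} for $f_k$ by downward induction on $k$. Given $\eps$, the inductive hypothesis gives $\kappa>0$ such that
\[
A=\{x:\ell_j(x)\ge\kappa\text{ for all }j>k\}
\]
satisfies $\limsup_i\nu_i(X\setminus A)\le\eps$. Fix $n$ as in \eqref{eq:expand}, and let $b$ bound $\|g\|$ on $\supp\mu^{*n}$.

Let $x\in A$ have $\ell_k(x)$ sufficiently small. By Lemma~\ref{lem:complex}, only one set is an admissible complex of complexity $k$ with $|\partial\cK|\le b^2\ell_k(x)$. Let $v\in\R^2$ be the holonomy of its longest boundary edge. Then $\ell_k(x)=|v|$, and $\ell_k(gx)\ge|gv|$ whenever $\|g\|\le b$. By \eqref{eq:expand} we get $\Delta_nf_k(x)\le-\lambda n/2$, and Lemma~\ref{lem:criterion} applies. The case $k=1$ is the assertion.
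\end{proof}

\subsection{Cycles are unstable}
For a $\Ga$-cycle $N$ and $x\in X\setminus N$ put
\[
\rho(x)=\inf\{|v|:e^vx\text{ is defined and lies in }N\},\qquad f_N(x)=\log^+\frac{\iota(x)}{\rho(x)}.
\]
Since $N$ is closed, $\rho>0$. By \eqref{eq:equiv} and \eqref{eq:iota}, $f_N$ is tame.

\begin{proposition}\label{prop:unstable}
Let $(\nu_i)$ be probability measures on $X\setminus N$ which are balanced for $f_N$ and tight in $X$. Then every limit point gives zero mass to $N$.
\end{proposition}

\begin{proof}
Let $\fs$ be the submodule tangent to $N$. By Lemma~\ref{lem:leaves}(1), every point close enough to a compact part of $N$ has the form $e^vy$, with $y\in N$ and $v\in\fs^\perp$ small. Moreover $\rho(e^vy)/|v|\to1$ as $v\to0$, uniformly for $y$ in compact sets.

Given $\eps$, choose a compact set $A$ with $\nu_i(A)\ge1-\eps$ for all $i$. Let $c$ bound $-\log\iota$ on $A$. Fix $n\ge4(c+1)/\lambda$ satisfying \eqref{eq:expand}. If $x\in A$ and $f_N(x)$ is large enough, then $x=e^vy$ as above. For $g\in\supp\mu^{*n}$ we have $gx=e^{gv}gy$, where $gv\in\fs^\perp$ and $gy$ lies in a fixed compact part of $N$. Hence
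\[
f_N(gx)-f_N(x)\le-\log\frac{|gv|}{|v|}+c+1,
\]
and so $\Delta_nf_N(x)\le-\lambda n/4$. Lemma~\ref{lem:criterion} now applies. The result follows because $N\cup\{f_N>R\}$ is a neighbourhood of $N$ for every $R$.
\end{proof}

\section{Equidistribution and orbit closures}\label{sec:end}

By Theorem~\ref{thm:full}(a) and (b), every $\mu$-stationary probability measure is a countable convex combination of the measures $\nu_N$. Note that $X$ is itself a cycle, and that a cycle properly contained in another one has smaller dimension.

\begin{proof}[Proof of Theorem~\ref{thm:full}(c)]
Let $N_x$ be a cycle of least dimension containing $x$. Almost surely, the empirical measures of the trajectory from $x$ are balanced for every $f_k$. They are also balanced for $f_N$, for each of the countably many cycles $N$ not containing $x$.

By Proposition~\ref{prop:tight} their limit points are probability measures. These are stationary by Breiman's law of large numbers \cite[Corollary 3.3]{BQ3}, and they are supported on $N_x$. A cycle properly contained in $N_x$ does not contain $x$, so it gets no mass by Proposition~\ref{prop:unstable}. Hence $\nu_{N_x}$ is the only limit point.
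\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:full}(d)]
Let $N$ be a cycle of least dimension which contains infinitely many terms of the sequence, and let $(N_i)$ be those terms. If $N'$ is a cycle properly contained in $N$, then $N_i\not\subset N'$ for large $i$. So $\nu_{N_i}(N')=0$ by Lemma~\ref{lem:leaves}(2). By Propositions~\ref{prop:tight} and~\ref{prop:unstable}, every limit point of $(\nu_{N_i})$ is an invariant probability measure on $N$ which gives no mass to any such $N'$. It is therefore $\nu_N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:walk}]
The classification is Theorem~\ref{thm:full}(a) and (b). The cycle in part (c) is closed and invariant, and $\Ga x$ is dense in it, so it equals $\overline{\Ga x}$. This gives (2), and (1) follows by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
Let $F$ be closed and $\Ga$-invariant. Let $\Ga_1<\Ga$ be finitely generated and Zariski dense. By Theorem~\ref{thm:walk}, $F$ is a union of $\Ga_1$-cycles, and hence of the maximal $\Ga_1$-cycles contained in it.

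Suppose that there are infinitely many maximal ones. Theorem~\ref{thm:full}(d) gives a cycle which contains infinitely many of them and which is the support of a limit of measures on $F$. This cycle lies in $F$, contradicting maximality. So $F$ is a finite union of leaves of finite volume.

By Lemma~\ref{lem:leaves}(2), every leaf contained in $F$ lies in one of these. So $F$ has finitely many maximal leaves. They have finite volume and are permuted by $\Ga$.
\end{proof}

In particular, every orbit closure of a Zariski dense subgroup is a single cycle.

\begin{proof}[Proof of Corollary~\ref{cor:bounded}]
We must show that a leaf of positive dimension is not compact. If the leaf is $G$-invariant, then $G$ can shrink any saddle connection. Otherwise the leaf is tangent to $\R^2\otimes w$ for some non-zero $w\in Z$, which we view as a non-constant function on $\Sigma$ modulo constants. On a compact leaf, the least distance between two points of $\Sigma$ with different values of $w$ would attain a minimum. The minimum would be realised by a saddle connection, and a small motion in $\R^2\otimes w$ would shorten it.
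\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
The locus $\mathcal E_D$ has rank one and $\dim Z=1$ \cite{McM2}. So a cycle in the cover $X$ is a finite set, a closed $G$-orbit, all of $X$, or a finite union of closed leaves of the isoperiodic foliation. For non-square $D$ the isoperiodic leaves are dense in $\mathcal E_D$ \cite{CDF,Yg}, which excludes the last case. So an infinite $\Ga$-orbit has $G$-invariant closure, and this closure is $\overline{Gx}$.
\end{proof}

\end{document}
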